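\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{lemgeneric}{Lemma \ref{lem:generic}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\im}{im}

\begin{document}

\begin{abstract}
Hadwiger conjectured in 1956 that every $n$-simplex can be cut into finitely many orthoschemes. This was known for $n\leq 5$. We prove it for all $n$, in Euclidean, spherical and hyperbolic geometry. The proof cuts a simplex so finely that each piece is close to an orthogonal product of polyhedra of lower dimension, and then inducts on a form of the conjecture which survives perturbation.
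\end{abstract}

\title{Dissections of Simplices into Orthoschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An \textsl{orthoscheme} is a simplex with vertices $p_0,\ldots,p_n$ whose edges $p_0p_1,\ldots,p_{n-1}p_n$ are pairwise orthogonal. By dropping perpendiculars from a point to the faces of a polytope one writes the polytope as a signed sum of orthoschemes. Thus orthoschemes generate the scissors congruence group, a fact on which volume computations have relied since Schl\"afli. Hadwiger \cite{hadwiger} conjectured that the signs are unnecessary: every simplex is a finite union of orthoschemes with disjoint interiors.

The difficulty is that the foot of a perpendicular may fall outside its face. Lenhard \cite{lenhard} proved the conjecture for $n=3$. The case $n=4$ is due to Kharazishvili, with improvements by Kaiser and by Tschirpke (see \cite{tschirpke93}), and Tschirpke \cite{tschirpke94} settled $n=5$. These proofs go through the possible patterns of dihedral angles. To our knowledge the conjecture has remained open in every dimension $n\geq 6$; see \cite{bkks} for a survey. Our main result is that it is true.

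\begin{theorem} \label{thm:main}
For every $n\geq 1$, every simplex in Euclidean $n$-space, and hence every polytope, can be dissected into finitely many orthoschemes. If the inradius of the simplex is at least $\rho$ times its diameter, the number of pieces can be bounded in terms of $n$ and $\rho$.
\end{theorem}

The conjecture is sometimes stated with the extra requirement that the number of pieces be bounded in terms of $n$ alone, as it is for $n\leq 5$. We do not prove that stronger statement.

Our use of fine subdivision has a parallel in section 8 of Zakharevich's paper \cite{zakharevich}. There scissors congruence is shown to be local: one may pass to a suitable class of polytopes which has ``sufficiently many covers'', and fine subdivision shows that small polytopes form such a class. We need none of the $K$-theory of that paper, but we too pass to a special class of polytopes, and do so twice. The first time, the class consists of polytopes which are nearly orthogonal products, together with thin pyramids which are nearly half-infinite prisms. Products can be handled by induction on the dimension, provided that the inductive hypothesis is stable under perturbation. The second time, we use subdivision to move between geometries, as \cite{zakharevich} does for locally isometric manifolds. Stability lets us do so even when the curvatures differ.

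\begin{theorem} \label{thm:curved}
Every spherical simplex and every compact hyperbolic simplex can be dissected into finitely many orthoschemes. Every hyperbolic simplex with ideal vertices can be dissected into finitely many orthoschemes with at most one ideal vertex each.
\end{theorem}

Both theorems are deduced in section \ref{sec:apps} from theorem \ref{thm:resolvable}, which is the statement proved by induction.

Three of our tools have relatives elsewhere. Centered polytopes are essentially the perfectly centered polytopes of Broadie \cite{broadie}. Our general position lemma is in the spirit of Thurston's jiggling lemma \cite{thurston}, and the Lov\'asz local lemma was used to perturb Delaunay meshes in \cite{bdg}. Aligning small cubes with a field of frames is a standard device in mesh generation.

Section \ref{sec:prelim} fixes notation and introduces centered polyhedra. Section \ref{sec:stable} sets up the inductive statement and checks it in dimensions one and two. Section \ref{sec:bricks} constructs the fine subdivision, and section \ref{sec:limits} completes the induction. Section \ref{sec:apps} contains the applications. The proof of the general position lemma is in the appendix.

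\section{Preliminaries} \label{sec:prelim}

\subsection{Notation}

Throughout, $E$ is a Euclidean vector space, $\Aff(E)$ is the space of affine functions on $E$, and $W$ is a finite-dimensional real vector space. A \textsl{polyhedron} is defined by finitely many weak affine inequalities, and a \textsl{cone} in $W$ by finitely many weak linear inequalities. From now on a \textsl{polytope} is a bounded polyhedron with nonempty interior; in particular it is convex. Faces are nonempty, and a polyhedron is a face of itself. A \textsl{dissection} is a finite cover by subsets with disjoint interiors. We write $\R_+^I$ for the nonnegative orthant of $\R^I$.

Let $f:E\to W$ be an affine map, with linear part $df$, and let $K\subseteq W$ be a cone. We say that $f$ \textsl{hits} a face $G$ of $K$ if $f(E)$ meets $\relint G$. In this case $f^{-1}G$ is a face of $f^{-1}K$, and
\begin{equation} \label{eq:faces}
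\relint f^{-1}G=f^{-1}(\relint G),\qquad \aff f^{-1}G=f^{-1}(\spn G).
\end{equation}
The first equality is \cite[Theorem 6.7]{rockafellar}, and the second follows because $\relint G$ is open in $\spn G$. The sets $f^{-1}(\relint G)$ partition $f^{-1}K$, so every face of $f^{-1}K$ arises in this way.

\subsection{Centered polyhedra}

\begin{definition}
Let $P\subseteq E$ be a polyhedron with nonempty interior. A point $c$ is a \textsl{center} of $P$ if, for every face $F$, the orthogonal projection $c_F$ of $c$ to $\aff F$ lies in $\relint F$. We call $P$ \textsl{centered} if it has a center.
\end{definition}

The condition is automatic when $F$ is a vertex. Segments and half-lines are centered, and a triangle is centered at its incenter.

\begin{lemma} \label{lem:centered}
An orthogonal product of centered polyhedra is centered. A centered polytope has a triangulation into orthoschemes, one for each complete flag of faces.
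\end{lemma}

\begin{proof}
The faces of a product are the products of faces, and projections to them are computed factorwise. This gives the first statement. For the second, since $c_F\in\relint F$ for all $F$, the simplices $c_{F_0}c_{F_1}\cdots c_{F_n}$ given by the complete flags $F_0\subset\cdots\subset F_n$ form a derived subdivision of the polytope. For $j>i$ the projection of $c_{F_j}$ to $\aff F_i$ is $c_{F_i}$. Hence $c_{F_{i+1}}-c_{F_i}$ is orthogonal to $F_i$, which contains all earlier edges of the path.
\end{proof}

\section{Stable dissections} \label{sec:stable}

A dissection need not survive when the facets of a polytope are moved independently. For example, two opposite edges of a cube lie in a plane along which we can cut, but after a perturbation they are skew. To avoid this we present a polytope as a slice of a cone, and use only those cuts which come from the cone.

\begin{definition}
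An affine map $f:E\to W$ is \textsl{transverse} to a cone $K$ if $\im df+\spn G=W$ for every face $G$ which it hits.
\end{definition}

Suppose that $K=\{\lambda_a\geq 0\}_{a\in A}$, and call $\lambda_a$ \textsl{active} at $x\in f^{-1}K$ if $\lambda_a(f(x))=0$. The active functionals span the annihilator of the smallest face containing $f(x)$. So transversality is equivalent to the following condition at every $x\in f^{-1}K$:
\begin{equation} \label{eq:dual}
\text{the map $\lambda\mapsto\lambda\circ f$ is injective on the span of the functionals active at $x$.}
\end{equation}

\begin{lemma} \label{lem:persist}
Let $K$ be a cone and let $f_k\to f$ be a convergent sequence of affine maps $E\to W$.
\begin{enumerate}
\item If $f$ is transverse to $K$, then $f$ hits every face which meets $f(E)$.
\item Suppose that $f^{-1}K$ is nonempty and bounded. Then the sets $f_k^{-1}K$ are uniformly bounded for large $k$. If a closed set $Z\subseteq K$ misses $f(E)$, it misses $f_k(E)$ for large $k$.
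\item Suppose that $f$ is transverse to $K$, that $c$ is a center of $f^{-1}K$, and that $G$ is a face meeting $f(E)$. Then for large $k$ we have $\im df_k+\spn G=W$, and the projection of $c$ to $f_k^{-1}(\spn G)$ lies in $f_k^{-1}(\relint G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f(x)\in G$, let $G_0$ be the smallest face containing $f(x)$, and let $w\in\relint G$. Write $w=df(\xi)+w_0$ with $w_0\in\spn G_0$. For small $t>0$,
\[f(x+t\xi)=(f(x)-tw_0)+tw\in G_0+\relint G\subseteq\relint G.\]

(2) If $x_k\in f_k^{-1}K$ and $|x_k|\to\infty$ along a subsequence, then a limit point $\xi$ of $x_k/|x_k|$ satisfies $df(\xi)\in K$. Then $f^{-1}K$ contains a ray, which is impossible. The statement about $Z$ follows by compactness.

(3) The composite $E\to W\to W/\spn G$ is surjective for $f$, hence for $f_k$ when $k$ is large. The projection of $c$ to the zero set of a surjective affine map depends continuously on the map. Call these projections $c_k$. The points $f_k(c_k)$ lie in $\spn G$ and converge to a point of $\relint G$, so they eventually lie in $\relint G$.
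\end{proof}

\begin{definition}
Finitely many cones $K_j\subseteq K$ \textsl{dissect $K$ along $f$} if there is an open set $\Omega\supseteq f(E)$ such that the $K_j$ cover $\Omega\cap K$ and the sets $\Omega\cap\inter K_j$ are disjoint. They form a \textsl{resolution} of $(K,f)$ if, in addition, $f$ is transverse to each $K_j$ and each $f^{-1}K_j$ is a centered polytope. We call $(K,f)$ \textsl{resolvable} if it has a resolution.
\end{definition}

In a dissection along $f$ we may discard the cones which miss $f(E)$, by shrinking $\Omega$. If $K$ has nonempty interior we may also discard the cones with empty interior, since the others are closed and cover a dense subset of $\Omega\cap K$.

In a resolution, let $G$ be the hit face of $K_j$ whose preimage is all of $f^{-1}K_j$. Then $f(E)\subseteq\spn G$, so transversality gives $\spn G=W$. Thus $f(E)$ meets $\inter K_j$, and $\inter f^{-1}K_j=f^{-1}(\inter K_j)$. In particular, the centered polytopes $f^{-1}K_j$ dissect $f^{-1}K$. Note also that resolvability is unchanged when $f$ is precomposed with a similarity.

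\begin{lemma} \label{lem:formal}
\leavevmode
\begin{enumerate}
\item If the $K_j$ dissect $K$ along $f$ and each $(K_j,f)$ is resolvable, then $(K,f)$ is resolvable.
\item If $(K,f)$ and $(K',f')$ are resolvable, so is $(K\times K',f\times f')$.
\item If $T:W\to W'$ is linear and $(K',Tf)$ is resolvable, so is $(T^{-1}K',f)$.
\item If $f^{-1}K\neq\emptyset$ and $f_k\to f$, a resolution of $(K,f)$ is a resolution of $(K,f_k)$ for all large $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), combine the resolutions and intersect the open sets. For (2), take products and use lemma \ref{lem:centered}.

For (3), pull back the cones $K_j'$ and the open set along $T$. Since $T(W)$ meets $\inter K_j'$, the interior of $T^{-1}K_j'$ is $T^{-1}(\inter K_j')$, so we obtain a dissection along $f$. The preimages in $E$ are unchanged. By \eqref{eq:faces}, a face of $T^{-1}K_j'$ hit by $f$ has span $T^{-1}(\spn G')$ for a face $G'$ hit by $Tf$. Finally, $T(\im df)+\spn G'=W'$ implies $\im df+T^{-1}(\spn G')=W$.

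For (4), lemma \ref{lem:persist}(2) shows that $f_k(E)$ eventually misses $K\setminus\Omega$. So the $K_j$ dissect $K$ along $f_k$, with open set $\Omega\cup(W\setminus K)$. It also shows that for large $k$ the set $f_k^{-1}K_j$ is bounded and every face of $K_j$ hit by $f_k$ meets $f(E)$. Now apply lemma \ref{lem:persist}(3) and \eqref{eq:faces}.
\end{proof}

\begin{definition}
A \textsl{simple system} on $E$ is an affine map $f=(f_i)_{i\in I}:E\to\R^I$, with $I$ finite, which is transverse to $\R_+^I$ and for which $P(f)=f^{-1}\R_+^I$ is nonempty and bounded. We call it resolvable if $(\R_+^I,f)$ is.
\end{definition}

Here transversality says that the $f_i$ vanishing at any given point of $P(f)$ have linearly independent gradients. Redundant inequalities, including positive constants, are allowed. By lemma \ref{lem:persist}(1), $P(f)$ is a polytope. The $f_i$ vanishing at a vertex $v$ form a basis of the affine functions vanishing at $v$, and by boundedness some $f_i$ is positive at $v$. So every $\varphi\in\Aff(E)$ has a \textsl{lift}, by which we mean a linear functional $\hat\varphi$ on $\R^I$ with $\hat\varphi\circ f=\varphi$.

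\begin{theorem} \label{thm:resolvable}
Every simple system on a Euclidean space of dimension $n\geq1$ is resolvable.
\end{theorem}

The proof is by induction on $n$. We end this section with the base cases.

\begin{lemma} \label{lem:low}
Theorem \ref{thm:resolvable} holds for $n\leq 2$.
\end{lemma}

\begin{proof}
For $n=1$ the orthant itself is a resolution, so let $n=2$.

Suppose that $f$ is transverse to a cone $K\subseteq\R_+^I$ and that $Q=f^{-1}K$ is a polygon. Let $\{\varphi=0\}$ be a line which meets $\inter Q$ and contains at most one vertex of $Q$. If it contains a vertex $v$, choose the lift $\hat\varphi$ in the span of the functionals active at $v$; otherwise choose any lift. We claim that $f$ is transverse to both cones $K\cap\{\pm\hat\varphi\geq0\}$. Off the line, and at $v$, the span in \eqref{eq:dual} is unchanged. At any other point of the line the old span is either zero or is generated by a lift of the equation of an edge. As $\varphi$ is not a multiple of that equation, \eqref{eq:dual} still holds.

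It therefore suffices to reduce $P(f)$ to centered polygons by successive cuts of this kind. Choose orthonormal coordinates in which no two vertices lie on a vertical line, and cut vertically through each vertex except the leftmost and the rightmost. We obtain two triangles, and trapezoids with two vertical sides of positive length. By further vertical cuts, make each trapezoid so narrow that both ends of its lower side are strictly lower than both ends of its upper side. If the upper side is not horizontal, cut horizontally through its lower end. If the lower side is not horizontal, cut horizontally through its higher end. What remains are triangles and rectangles, and these are centered.
\end{proof}

\section{Bricks} \label{sec:bricks}

In this section and the next, $f:E\to W=\R^I$ is a simple system with $\dim E=n\geq3$, and $P=P(f)$. For a vertex $v$ put $I(v)=\{i: f_i(v)=0\}$. Let $\pi_v:W\to E$ be the affine surjection defined by
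\[f_i(\pi_vw)=w_i\qquad\text{for } i\in I(v).\]
Fix $r>0$ so small that the closed balls of radius $3r$ about the vertices are disjoint, and $f_i>0$ on the ball about $v$ whenever $i\notin I(v)$. Let $P^\circ$ be the compact set obtained from $P$ by removing the open balls of radius $r$ about the vertices.

We first choose, near each point of $P^\circ$, the directions in which to cut.

\begin{lemma} \label{lem:field}
There is a continuous map $S$ from $P^\circ$ to the symmetric operators on $E$ such that
\begin{enumerate}
\item $S(x)$ is never a scalar;
\item if $f_i(x)=0$ then $S(x)\nabla f_i=0$;
\item if $|x-v|=r$ for a vertex $v$, then $S(x)$ is a positive multiple of the orthogonal projection onto $\R(x-v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $v$ and $v'$ ranging over the vertices, put
\[S_0(x)=\sum_v\omega_v(x)\,(x-v)(x-v)^T,\qquad \omega_v(x)=\prod_{i\notin I(v)}f_i(x)\prod_{v'\neq v}(|x-v'|-r).\]
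The weights $\omega_v$ are nonnegative on $P^\circ$. If $f_i(x)=0$, only vertices with $f_i(v)=0$ contribute, and for these $x-v$ is orthogonal to $\nabla f_i$. If $|x-v|=r$, only $v$ contributes, and its weight is positive. So $S_0$ satisfies (2) and (3).

Let $\psi(x)=\prod_if_i(x)\prod_v(|x-v|-r)$, and let $Z$ be its zero set in $P^\circ$. On $Z$ the operator $S_0$ is singular. It is also nonzero there: if $x$ is on none of the spheres, then $\omega_v(x)>0$ for any vertex $v$ of the smallest face containing $x$. Thus $S_0$ is not a scalar on $Z$.

Now let $S=S_0+\psi B$ for a constant symmetric operator $B$. At a point $x$ of the open set $P^\circ\setminus Z$, this is the scalar $\alpha$ exactly when $B=(\alpha-S_0(x))/\psi(x)$. So the operators $B$ to be avoided form the smooth image of a manifold of dimension $n+1$. Since $n\geq3$, we have $n+1<n(n+1)/2$, and this image has measure zero.
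\end{proof}

Let $h>0$ be small. Choose a maximal $h$-separated set $X\subseteq P^\circ$, and for each vertex $v$ a maximal $h$-separated set $X_v\subseteq P\cap\{|y-v|=r\}$. To each point $x$ of each of these sets we attach a polytope, called a \textsl{brick} with \textsl{base point} $x$. It is defined by inequalities $\varphi\geq0$. We call the functions $\varphi$ its \textsl{walls}, and each has its own parameter $\tau_\varphi\in[3,4]$.

For $x\in X$ choose an orthonormal eigenbasis $e_1,\ldots,e_n$ of $S(x)$. The \textsl{box} at $x$ has the $2n$ walls
\[\varphi(y)=\tau_\varphi h\pm\langle e_j,y-x\rangle.\]
For $x\in X_v$ put $u=(x-v)/r$ and choose an orthonormal basis $e_1,\ldots,e_{n-1}$ of $u^\perp$. The \textsl{spike} at $x$ is the pyramid with apex $v$ which has $2n-2$ \textsl{lateral} walls and one \textsl{cap}, given respectively by
\[\varphi(y)=\tau_\varphi h\,\frac{\langle u,y-v\rangle}{r}\pm\langle e_j,y-x\rangle\qquad\text{and}\qquad\varphi(y)=\tau_\varphi h-\langle u,y-x\rangle.\]
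Thus every wall of a brick based at $x$ has the form
\begin{equation} \label{eq:wall}
\varphi(y)=\tau_\varphi h\,m_\varphi(y)+\langle\nu_\varphi,y-x\rangle,
\end{equation}
where $\nu_\varphi$ is a unit eigenvector of $S(x)$ and $m_\varphi$ is an affine function with $|m_\varphi(y)-1|\leq|y-x|/r$.

Put $b=4\sqrt n$ and $R=6b$. Two bricks are \textsl{neighbors} if their base points are at distance at most $Rh$. The base points form a union of two $h$-separated sets, so the number of neighbors of a brick is bounded in terms of $n$.

\begin{lemma} \label{lem:bricks}
For small $h$ and any parameters the following hold.
\begin{enumerate}
\item For each $y\in P$ which is not a vertex there is a brick all of whose walls are positive at $y$. If $|y-v|\leq r$, we may take it to be a spike with apex $v$.
\item Two bricks which are not neighbors are disjoint, or are spikes meeting only in a common apex.
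\item A spike lies within distance $2r$ of its apex, and neighboring spikes have the same apex.
\end{enumerate}
\end{lemma}

\begin{proof}
A point of $P^\circ$ is within $h$ of some $x\in X$, and the walls of that box are positive there. If $0<|y-v|\leq r$, extend the segment $vy$ to a point $y'\in P$ with $|y'-v|=r$. It is within $h$ of some $x\in X_v$, and the walls of that spike are positive at $y'$. They are nonnegative at $v$, hence positive at $y$. This proves (1).

A box lies within $bh$ of its base point. A point of a spike has the form $y=v+s(u+z)$ with $z\perp u$, $|z|\leq bh/r$ and $0\leq s\leq r+4h\leq 2r$. This gives (3). If two spikes share a point $y\neq v$, both of their axes make an angle at most $bh/r$ with $y-v$, so their base points are within $2bh$. If a point $y$ of a spike lies in a box, then $|y-v|\geq r-bh$. Hence $s\geq r-3bh$, and $y$ is within $5bh$ of the base point of the spike. This proves (2).
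\end{proof}

We now fix the parameters so that walls with nearly dependent normals have no common zero nearby.

\begin{lemma} \label{lem:generic}
There is a constant $0<\delta<(2R)^{-2}$ such that for all small $h$ the parameters can be chosen with the following property. Let $U$ be a brick with base point $x$, let $J$ be a set of walls of $U$ and its neighbors, and let $I'\subseteq I$ be such that the $f_i$ with $i\in I'$ have a common zero in $P$. If some unit vector $a\in\R^{J\sqcup I'}$ satisfies
\begin{equation} \label{eq:dep}
\Big|\sum_{\varphi\in J}a_\varphi\nu_\varphi+\sum_{i\in I'}a_i\nabla f_i\Big|<\delta,
\end{equation}
then some unit vector satisfies both \eqref{eq:dep} and
\begin{equation} \label{eq:off}
\Big|\sum_{\varphi\in J}a_\varphi\varphi(x)+\sum_{i\in I'}a_if_i(x)\Big|\geq\sqrt\delta\,h.
\end{equation}
\end{lemma}

The proof is a short probabilistic argument, which is given in appendix \ref{app:generic}.

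Next we pass from $E$ to $W$. A lateral wall of a spike with apex $v$ vanishes at $v$, so it is a linear combination of the $f_i$ with $i\in I(v)$. Lift it to the same combination of the coordinates $w_i$, so that $\hat\varphi=\varphi\circ\pi_v$. Lift all other walls arbitrarily. For a brick $U$ put
\[\hat U=\{w\in\R_+^I:\hat\varphi(w)\geq0\text{ for all walls $\varphi$ of $U$}\}.\]
Order the bricks, with all spikes before all boxes.

\begin{definition}
A \textsl{cell} of $U$ is a cone of the form $\hat U\cap\bigcap_\varphi\{\epsilon_\varphi\hat\varphi\geq0\}$. Here $\varphi$ runs over the walls of the earlier neighbors of $U$, and the signs $\epsilon_\varphi=\pm1$ are such that each earlier neighbor has at least one wall with sign $-1$.
\end{definition}

\begin{lemma} \label{lem:cells}
For small $h$, the cells which have nonempty interior and meet $f(E)$ dissect $\R_+^I$ along $f$.
\end{lemma}

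\begin{proof}
It suffices to prove this for the family of all cells. We first check that for each $y\in P$ the cones $\hat U$ cover a neighborhood of $f(y)$ in $\R_+^I$. If $y$ is not a vertex, this follows from lemma \ref{lem:bricks}(1). Let $w\in\R_+^I$ be near $f(v)$ for a vertex $v$. Then $\pi_vw$ is a point of $P$ near $v$, so it lies in a spike $U$ with apex $v$. The lifted lateral walls of $U$ are then nonnegative at $w$, and the lifted cap is positive by continuity.

So there is an open set $\Omega\supseteq f(E)$ such that the $\hat U$ cover $\Omega\cap\R_+^I$. Remove from $\Omega$ the closed sets $\hat U\cap\hat U'$ with $U\cap U'=\emptyset$, all of which miss $f(E)$. A point of $\Omega\cap\R_+^I$ lies in a cell of the first brick $U$ for which $\hat U$ contains it.

Two cells of the same brick, or of neighboring bricks, lie on opposite sides of a hyperplane. By lemma \ref{lem:bricks}(2), the only case left is that of two spikes meeting exactly in their apex $v$. Their lateral inequalities then have $v$ as their only common solution. So $\hat U\cap\hat U'$ is contained in $\pi_v^{-1}(v)$, which has empty interior.
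\end{proof}

\section{Limits of cells} \label{sec:limits}

We now show that when $h$ is small, every cell is close enough to a product for the inductive hypothesis to apply.

\begin{proposition} \label{prop:cells}
Assume theorem \ref{thm:resolvable} in dimensions less than $n$, and choose the parameters as in lemma \ref{lem:generic}. If $h$ is small enough, $(K,f)$ is resolvable for every cell $K$ which has nonempty interior and meets $f(E)$.
\end{proposition}

\begin{proof}
Let $h_k\to0$, and let $K_k$ be such a cell for $h=h_k$, belonging to a brick $U_k$ with base point $x_k$. It suffices to show that $(K_k,f)$ is resolvable for infinitely many $k$, so we may pass to subsequences freely.

The number of inequalities defining $K_k$, including the inequalities $w_i\geq0$, is bounded. We may therefore index them by a fixed set $A$, in such a way that the kind and the sign of each inequality, and the vertex or index $i$ associated to it, do not depend on $k$. We may also assume that $x_k\to x_\infty\in P^\circ$.

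Put $\sigma_k(z)=x_k+h_kz$. By \eqref{eq:wall}, for each wall $\varphi$ involved, the affine functions $h_k^{-1}\varphi\circ\sigma_k$ form a bounded sequence in $\Aff(E)$, and we may assume that they converge. The gradient of the limit is $\lim\nu_\varphi$, which is an eigenvector of $S(x_\infty)$ by continuity. For $i\in I$ we may assume that $f_i(x_k)/h_k$ has a limit in $[0,\infty]$. If the limit is finite, then $h_k^{-1}f_i\circ\sigma_k$ converges and $f_i(x_\infty)=0$, so its gradient $\nabla f_i$ lies in $\ker S(x_\infty)$. If it is infinite, then $f_i(x_k)^{-1}f_i\circ\sigma_k$ converges to the constant $1$.

Let $T_k:W\to\R^A$ be the linear map whose components are the defining functionals of $K_k$, multiplied by these positive normalizing factors. Then
\[K_k=T_k^{-1}\R_+^A,\qquad g_k:=T_kf\sigma_k\longrightarrow g,\]
and each nonzero gradient of a component of $g$ is an eigenvector of $S(x_\infty)$. We claim that
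\begin{equation} \label{eq:simple}
\text{if $|z|\leq2R$, the components of $g$ vanishing at $z$ have independent gradients.}
\end{equation}
Suppose not. These components come from a set $J$ of walls and a set $I'\subseteq I$, and $f_i(x_\infty)=0$ for $i\in I'$. For large $k$, \eqref{eq:dep} then has a solution, so there is a unit vector $a^k$ satisfying \eqref{eq:dep} and \eqref{eq:off}. A limit point of the $a^k$ gives a linear combination $\Phi$ of these components with $|\nabla\Phi|\leq\delta$ and $|\Phi(0)|\geq\sqrt\delta$. Since $\Phi(z)=0$, we get $|z|\geq\delta^{-1/2}>2R$, a contradiction.

\medskip\noindent
\textsl{Case 1: each $U_k$ is a box, or each is a spike whose apex is not in $f^{-1}K_k$.}
The earlier neighbors of a spike are spikes with the same apex. Their lateral walls vanish at the apex and their caps are positive there. So in the second alternative some cap has sign $-1$. Let $u$ be the limit of the axes. The limits of this cap and of the walls of $U_k$ force $-R\leq\langle u,z\rangle\leq4$, and confine the component of $z$ in $u^\perp$ to the ball of radius $b$. For a box, the limits of the walls of $U_k$ force $|z|\leq b$.

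In either case $P(g)=g^{-1}\R_+^A$ lies in the ball of radius $2R$, and no nonzero vector $\xi$ has $dg(\xi)\in\R_+^A$. As in the proof of lemma \ref{lem:persist}(2), the nonempty sets $g_k^{-1}\R_+^A$ are uniformly bounded for large $k$, so $P(g)\neq\emptyset$. By \eqref{eq:simple}, $g$ is a simple system.

Let $V$ be an eigenspace of $S(x_\infty)$. Then $0<\dim V<n$, and every eigenvector lies in $V$ or in $V^\perp$. So $g$ is the product of a simple system on $V$ and a simple system on $V^\perp$; the constant components may be put in either factor. Both factors are resolvable by induction. Parts (2), (4) and (3) of lemma \ref{lem:formal} show in turn that $g$ is resolvable, that $g_k$ is resolvable for large $k$, and that $(K_k,f)$ is resolvable for large $k$.

\medskip\noindent
\textsl{Case 2: each $U_k$ is a spike whose apex $v$ lies in $f^{-1}K_k$.}
Now all caps have sign $+1$. Let $u_k\to u$ be the axes, and put $H=u^\perp$ and $v_k=\sigma_k^{-1}(v)=-(r/h_k)u_k$. Write $A=A_0\sqcup A_1$, where $A_0$ consists of the lateral walls and of $I(v)$. Write $g_k=(g_k^0,g_k^1)$ and $T_k=(T_k^0,T_k^1)$ accordingly. By our choice of lifts,
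\begin{equation} \label{eq:apex}
g_k^0(v_k)=0\qquad\text{and}\qquad T_k^0=g_k^0\,\sigma_k^{-1}\pi_v.
\end{equation}
Since $g_k^0(0)$ is bounded, the first equation gives $dg^0(u)=0$. The components of $g^1$ are constants $1$, and limits of caps, which have the form $t_a-\langle u,z\rangle$ with $|t_a|\leq2R$. Thus $g$ is a product $g^0\times g^1$ on $H\times\R u$. By \eqref{eq:simple} the $t_a$ are distinct. So $g^1$ is transverse to $\R_+^{A_1}$, and the preimage of this orthant is a half-line.

Let $C_k=(g_k^0)^{-1}\R_+^{A_0}\subseteq E$. It is a union of rays from $v_k$. It is not reduced to $v_k$, by \eqref{eq:apex} and the fact that $K_k$ has nonempty interior. The directions of its rays tend uniformly to $u$, so for large $k$ each of them crosses $H$. The sets $C_k\cap H$ are thus nonempty. The lateral walls of $U_k$ converge on $H$ to the walls of a box in the ball of radius $b$, so these sets are uniformly bounded. With \eqref{eq:simple}, this shows that $g^0$ is a simple system on $H$. By induction it has a resolution $\{L_j\}$. Put $M_j=L_j\times\R_+^{A_1}$. We claim that for large $k$ the cones $T_k^{-1}M_j$ form a resolution of $(K_k,f)$.

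By lemma \ref{lem:formal}(4), the sets $H\cap(g_k^0)^{-1}L_j$ dissect $C_k\cap H$. Hence the sets $(g_k^0)^{-1}L_j$ dissect $C_k$. By \eqref{eq:apex} and the surjectivity of $\pi_v$, the cones $T_k^{-1}M_j$ dissect $K_k$.

Fix $j$. The map $g$ is transverse to $M_j$, and $g^{-1}M_j$ is the product of a centered polytope and a half-line, so it has a center $c$. Let $G=G_0\times G_1$ be a face of $M_j$, and suppose that for infinitely many $k$ there is a point $z_k\neq v_k$ with $g_k(z_k)\in\relint G$. We check that $G$ meets $g(E)$. Moving $z_k$ along its ray into $H$ shows that $G_0$ meets $g_k^0(H)$. So $G_0$ meets $g^0(H)$ by lemma \ref{lem:persist}(2). If $G_1$ is the whole orthant, it certainly meets $g^1(\R u)$. Otherwise a cap vanishes at $\sigma_k(z_k)$, because the $f_i$ with $i\notin I(v)$ are positive on $U_k$. Then the $z_k$ are bounded, as in case 1, and a limit point shows that $G_1$ meets $g^1(\R u)$.

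Lemma \ref{lem:persist}(3) therefore applies to every such $G$. For large $k$ it gives the centering condition for $c$ at every face of $g_k^{-1}M_j$ other than the vertex $v_k$, where there is nothing to check. The polyhedron $g_k^{-1}M_j$ contains $c$ in its interior and is contained in $\sigma_k^{-1}U_k$, so it is a centered polytope.

The same lemma gives the transversality condition for $g_k$ and $M_j$ at all points other than $v_k$. As in the proof of lemma \ref{lem:formal}(3), this implies \eqref{eq:dual} for $f$ and $T_k^{-1}M_j$ at all points other than $v$. At $v$ the active functionals are linear combinations of the components of $T_k^0$, and hence of the $w_i$ with $i\in I(v)$. The corresponding $f_i$ are linearly independent, so \eqref{eq:dual} holds at $v$ as well. This proves the claim.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:resolvable}]
The cases $n\leq2$ are lemma \ref{lem:low}. For $n\geq3$, take $h$ small and combine lemma \ref{lem:cells}, proposition \ref{prop:cells} and lemma \ref{lem:formal}(1).
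\end{proof}

\section{Orthoschemes} \label{sec:apps}

It remains to deduce the theorems stated in the introduction.

\subsection*{Euclidean simplices.}

\begin{proof}[Proof of theorem \ref{thm:main}]
The barycentric coordinates of a simplex form a simple system. By theorem \ref{thm:resolvable} the simplex has a dissection into centered polytopes, and by lemma \ref{lem:centered} each of these has a dissection into orthoschemes.

Suppose that the least possible number of pieces tends to infinity along a sequence of simplices of diameter $1$ and inradius at least $\rho$. After translating and passing to a subsequence, the simplices converge to a simplex, and their barycentric coordinates converge too. By lemma \ref{lem:formal}(4), a single resolution serves for all but finitely many of them. The number of orthoschemes it produces is at most the total number of chains of faces of its cones. This is a contradiction.
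\end{proof}

\subsection*{Spherical and hyperbolic simplices.}

In constant curvature, a simplex $p_0\cdots p_n$ is an orthoscheme if for each $i$ the faces $p_0\cdots p_i$ and $p_i\cdots p_n$ are orthogonal. Equivalently, the facets opposite $p_i$ and $p_j$ are orthogonal whenever $|i-j|\geq2$. The second form also makes sense when there are ideal vertices.

Call a compact convex polytope centered at $c$ if the relative interior of each face $F$ contains the foot $c_F$ of a perpendicular from $c$. In the spherical case we also require that the diameter be less than $\pi/2$. In the linear model in $\R^{n+1}$ or $\R^{n,1}$, the point $c_F$ is the normalized orthogonal projection of $c$ to the linear span of $F$. So $c_F$ projects to $c_{F'}$ whenever $F'\subseteq F$, and the proof of lemma \ref{lem:centered} again gives a triangulation into orthoschemes.

\begin{proof}[Proof of theorem \ref{thm:curved}]
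Let $Y_\kappa=\{y\in\R^n:1+\kappa|y|^2>0\}$, with the metric
\[q_\kappa=\frac{(1+\kappa|y|^2)|dy|^2-\kappa\langle y,dy\rangle^2}{(1+\kappa|y|^2)^2}.\]
This is the projective model of an open hemisphere for $\kappa=1$, and of hyperbolic space for $\kappa=-1$. Its geodesics are straight lines, and multiplication by $m$ is a similarity $Y_\kappa\to Y_{\kappa/m^2}$. A point $p$ of an affine subspace $F$ is the foot of a perpendicular from $c$ when $q_{\kappa,p}(c-p,\xi)=0$ for all $\xi$ parallel to $F$. For $\kappa=0$ this is a nonsingular linear system in $p$. By the implicit function theorem it has a solution depending continuously on $(\kappa,F)$ near any $(0,F_0)$.

Let $\Delta\subseteq Y_\kappa$ be a compact simplex, where $\kappa=\pm1$. Choose affine coordinates with $\Delta=\{1\geq t_1\geq\cdots\geq t_n\geq0\}$. Cut $\Delta$ along the hyperplanes on which some $t_i$ or some $t_i-t_j$ lies in $\frac1m\Z$. Each piece is a translate of $1/m$ times one of $n!$ fixed simplices. It suffices to show that for large $m$ every piece has a dissection into orthoschemes.

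Suppose that, for infinitely many $m$, some piece $\Delta_m$ has none. Move a vertex of $\Delta_m$ to the origin by an isometry, and multiply by $m$. These isometries range over a compact set. So along a subsequence the resulting simplices $\Delta_m'\subseteq Y_{\kappa/m^2}$ converge to a nondegenerate Euclidean simplex $\Delta'$. By theorem \ref{thm:resolvable}, $\Delta'$ has a dissection into centered polytopes. Transport it to $\Delta_m'$ by the affine map matching the vertices. These maps tend to the identity and $\kappa/m^2\to0$. By the continuity of the feet, the transported pieces are centered in $Y_{\kappa/m^2}$ for large $m$. This is a contradiction, and the compact case follows.

Finally, consider a hyperbolic simplex with ideal vertices; we may assume $n\geq2$. After a derived subdivision it has at most one ideal vertex, which we place at $\infty$ in the upper half-space. The simplex is then the part of a vertical column over a Euclidean $(n-1)$-simplex which lies above a hemisphere. By theorem \ref{thm:main} we may assume that this Euclidean simplex is an orthoscheme $p_1\cdots p_n$. Cut the column along a large hemisphere centered at $p_1$. The lower part is a compact convex polytope, to which the compact case applies. The upper part is a simplex whose vertices are $\infty$ and one point above each $p_i$. Its vertical facets meet at the dihedral angles of $p_1\cdots p_n$, and the hemisphere is orthogonal to those which pass above $p_1$. So the upper part is an orthoscheme.
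\end{proof}

\subsection*{Limits of the method.}

Our dissections are not face-to-face, since adjacent cells are resolved independently. Thus we say nothing about the existence of nonobtuse triangulations, for which see \cite{bkks}. The size of $h$ comes from a compactness argument, so we obtain no explicit count of the pieces, and no control as the simplex degenerates.

\appendix

\section{Proof of lemma \ref{lem:generic}} \label{app:generic}

We use the Lov\'asz local lemma in the following form \cite[Corollary 5.1.2]{alonspencer}. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others. If $ep(D+1)\leq1$, then with positive probability none of them occurs.

\begin{proof}[Proof of lemma \ref{lem:generic}]
Call a triple $(U,J,I')$ as in the statement a \textsl{test} if \eqref{eq:dep} has a unit solution, and fix one such solution $a$ for each test. These data do not depend on the parameters $\tau_\varphi$. Choose the parameters independently and uniformly in $[3,4]$, and say that a test \textsl{fails} if \eqref{eq:off} is false for its vector $a$.

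Let $M$, depending only on $n$, bound the total number of walls of a brick and its neighbors. Each brick has at most $2^{M+|I|}$ tests, and each test involves at most $M$ parameters. A parameter occurs only in the tests of its own brick and of the neighbors of that brick. So there is a number $D$, independent of $h$ and $\delta$, such that each test shares parameters with at most $D$ others.

Since $f$ is a simple system, there is a constant $0<\eta\leq1$ such that
\[\Big|\sum_{i\in I'}s_i\nabla f_i\Big|\geq\eta|s|\]
for every $I'$ as in the statement and every $s\in\R^{I'}$. Assume that $\delta<\eta/2$. We claim that every test has a wall $\varphi$ with $|a_\varphi|\geq\eta/(4M)$. Otherwise the part of $a$ in $\R^{I'}$ would have length at least $3/4$, and the left side of \eqref{eq:dep} would be at least $3\eta/4-\eta/4>\delta$.

For this $\varphi$ we have $m_\varphi(x)\geq1-Rh/r\geq1/2$ when $h$ is small. Fix all the other parameters. By \eqref{eq:wall}, the sum in \eqref{eq:off} is an affine function of $\tau_\varphi$ whose slope has absolute value at least $\eta h/(8M)$. So the test fails with probability at most $p=16M\sqrt\delta/\eta$. Choose $\delta<\min(\eta/2,(2R)^{-2})$ so small that $ep(D+1)\leq1$. Then there is a choice of parameters for which no test fails.
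\end{proof}

\end{document}
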